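\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate, fullpage}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\OE}{\cO_{\mathcal{E}}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\CC_p}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\Qpur}{\breve{\QQ}_p}
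\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-vanishing of cyclotomic twists for $\GL_2$ at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

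\begin{document}

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2$ over an arbitrary number field $F$, with even weights $\ge 4$. We prove that $L(\tfrac12, \pi\otimes\chi) \ne 0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor, whenever $p$ splits completely in $F$, is prime to the level, and exceeds the weights. No ordinarity or slope condition is imposed. We also determine the $p$-adic valuations of these $L$-values up to a bounded error. The main new tool is a zero estimate for products of Frobenius matrices at $p$-power roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

Rohrlich proved that the central $L$-value of an elliptic newform is non-zero after twisting by almost every character of $p$-power conductor \cite{Roh84, Roh88}. Over a number field of degree $d$ the corresponding $L$-functions have degree $2d$ over $\QQ$, and the analogue for cyclotomic twists is open in general. Dimitrov, Januszewski and Raghuram \cite{DJR} obtained it for Hilbert modular forms which are \emph{ordinary} at $p$ and have a non-central critical value. In that case a bounded $p$-adic $L$-function carries non-vanishing from $s = \tfrac32$ to $s = \tfrac12$. At a non-ordinary prime the $p$-adic $L$-function is unbounded, it may have infinitely many zeros, and the argument stops.

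In this paper we remove the ordinarity hypothesis at completely split primes, over any number field. Our main result, Theorem \ref{mainthm}, implies that if $\pi$ has even weights $\ge 4$, and $p$ splits completely in $F$, is prime to the level and exceeds the weights, then $L(\tfrac12, \pi\otimes\chi) \ne 0$ for all but finitely many $\chi$ of $p$-power conductor (Corollary \ref{cor:main}). Earlier results are discussed in Remark \ref{rmk:known}. The proof writes each twisted $L$-value as a linear combination of the values of at most $2^d$ bounded measures, with coefficients given by a product of matrices whose length grows with the conductor. The difficulty is to exclude cancellation in this sum. We do so in \S\ref{sect:zero}, by showing that repeated cancellation would make a certain local Galois representation reducible.

\section{A zero estimate}\label{sect:zero}

\subsection{Setup}

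Let $p$ be an odd prime, and $v_p$ the valuation on $\Cp$ with $v_p(p) = 1$. We use the following notation.
\begin{itemize}
\item $E \subset \Cp$ is a finite extension of $\Qp$, with ring of integers $\cO$, and $\Qpur = W(\Fpbar)[1/p]$.
\item $\fS = \cO[[X]]$, with the $\cO$-linear Frobenius $\varphi(X) = (1+X)^p - 1$, and $q = \varphi(X)/X$. The $p$-adic completion $\OE$ of $\fS[1/X]$ is a discrete valuation ring in which $q$ is a unit.
\item $\varepsilon = (\varepsilon_i)$ is a compatible system of roots of unity, with $\varepsilon_i$ of order $p^i$. We set $A^+ = W(\cO_{\Cp^\flat}) \otimes_{\Zp} \cO$ and $A = W(\Cp^\flat) \otimes_{\Zp} \cO$, and embed $\fS \subset A^+$ and $\OE \subset A$ by $X \mapsto [\varepsilon] - 1$.
\item $\theta : A^+ \to \cO_{\Cp}$ is the $\cO$-linear extension of Fontaine's map, and $\theta_k = \theta \circ \varphi^{-k-1}$. Thus $\theta_k(f) = f(\varepsilon_{k+1} - 1)$ for $f \in \fS$.
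\item $H$ is the absolute Galois group of $\Qp(\mu_{p^\infty})$, and $H_0$ is its inertia subgroup.
\end{itemize}

\begin{definition}
A matrix $P \in M_n(\fS)$ has \emph{finite height} if $\det P \in q^c \fS^\times$ for some $c \ge 0$.
\end{definition}

For such a $P$, the operator $P^{-1}\varphi$ makes the space of column vectors $\OE^n$ an \'etale $\varphi$-module. By Fontaine's equivalence \cite[A1]{Fon} there is $U \in \GL_n(A)$ with $\varphi(U) = PU$, and the associated representation $\rho_P : H \to \GL_n(\cO)$ is given by $\sigma(U) = U\rho_P(\sigma)$.

\begin{lemma}
The entries of $U$ lie in $A^+$.
\end{lemma}

\begin{proof}
For $x = \sum p^i[x_i] \in W(\Cp^\flat)$, let $w_N(x)$ be the least valuation of $x_0, \dots, x_{N-1}$. Extend $w_N$ to matrices over $A$ using a $\Zp$-basis of $\cO$. As $P$ has entries in $A^+$, we have $p\, w_N(U) = w_N(PU) \ge w_N(U)$. So $w_N(U) \ge 0$ for all $N$.
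\end{proof}

\subsection{A limit field}\label{sect:limit}

Fix integers $k_1 < k_2 < \cdots$ and a non-principal ultrafilter $\cF$ on the set of indices. Let $\cK$ be the ring of bounded sequences in $\Cp$, modulo those tending to $0$ along $\cF$. With the absolute value $\lim_{\cF}|x_i|$, this is a complete valued field, containing $\Cp$ as the constant sequences. Define $\iota : A^+ \to \cO_{\cK}$ by $\iota(x) = (\theta_{k_i}(x))_i$.

\begin{lemma}\label{lem:disjoint}\
\begin{enumerate}[(i)]
\item The map $\iota$ extends to $A \to \cO_{\cK}$. The extension is isometric on $W(\Cp^\flat)$, and it maps $W(\Fpbar)$ onto $W(\Fpbar) \subset \Cp$.
\item The subfields $B = \iota(W(\Cp^\flat))[1/p]$ and $\Cp$ of $\cK$ are linearly disjoint over $\Qpur$.
\end{enumerate}
\end{lemma}

\begin{proof}
For non-zero $x \in \cO_{\Cp^\flat}$ we have $|\theta_k([x])| = |x|^{1/p^{k+1}} \to 1$, so $\iota([x])$ is a unit. Since $W(\Cp^\flat)$ is obtained from $W(\cO_{\Cp^\flat})$ by inverting these elements and completing $p$-adically, $\iota$ extends. It is isometric on $W(\Cp^\flat)$ because every non-zero element is a power of $p$ times a unit. On $W(\Fpbar)$ it is the automorphism $\lim_{\cF}\varphi^{-k_i-1}$.

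For (ii), let $x \in B^n$ have entries linearly independent over $\Qpur$. By equivalence of norms there is $C > 0$ with $|c \cdot x| \ge C|c|$ for all $c \in \Qpur^n$. A finite extension $K/\Qpur$ has a basis $1, \varpi, \dots, \varpi^{l-1}$ whose valuations are distinct modulo $\ZZ$, while $v_p(B^\times) = \ZZ$. So for $c = \sum \varpi^t c_t \in K^n$ we get
\[ |c\cdot x| = \max_t |\varpi^t|\,|c_t \cdot x| \ge C|c|. \]
By density the same inequality holds for all $c \in \Cp^n$.
\end{proof}

\subsection{The estimate}

\begin{theorem}\label{thm:zero}
Let $P \in M_n(\fS)$ have finite height, and suppose $\rho_P|_{H_0}$ is absolutely irreducible over $E$. Let $Q_0, Q_1, \ldots \in M_n(\fS)$ satisfy $Q_i \equiv \varphi^i(P) \bmod p^{i+1}$. Let $\lambda \in \cO^n$ be a non-zero row vector and $\bz \in \fS^n$ a non-zero column vector, and put
\[ f_k = \lambda\, Q_{k-1}\cdots Q_1 Q_0\, \bz \in \fS. \]
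Then there is a constant $C$ such that $v_p(f_k(\zeta - 1)) \le C$ for all sufficiently large $k$ and all roots of unity $\zeta$ of order $p^{k+1}$.
\end{theorem}

\begin{proof}
Suppose not. Then $f_{k_i}(\zeta_i - 1) \to 0$ for some $k_1 < k_2 < \cdots$ and some $\zeta_i$ of order $p^{k_i+1}$. Choose elements of $G_{\Qp}$ sending $\zeta_i$ to $\varepsilon_{k_i+1}$, and pass to a subsequence on which they all agree on $E$. The hypotheses do not involve the embedding of $E$ in $\Cp$. After changing this embedding, we may therefore assume that $\theta_{k_i}(f_{k_i}) \to 0$. We form $\cK$ and $\iota$ for this sequence.

\emph{Step 1: removing the perturbation.} Put
\[ Y_M = \left(\varphi^{M-1}(P)\cdots\varphi(P)P\right)^{-1} Q_{M-1}\cdots Q_0 \in M_n(\OE), \qquad Y_0 = 1. \]
Since $P \in \GL_n(\OE)$, we have $Y_{M+1} \equiv Y_M \bmod p^{M+1}$. So $Y_M$ converges to a matrix $Y \equiv 1 \bmod p$, and $Y\bz \ne 0$. Set $y = U^{-1}Y\bz \in A^n$.

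\emph{Step 2: passing to the limit.} For $M \le k$ we have
\[ \varphi^{k-1}(P)\cdots\varphi^M(P)\cdot\varphi^M(U) = \varphi^k(U), \]
and the matrix $U_0 = \theta_k(\varphi^k U) = \theta(\varphi^{-1}U) \in M_n(\Cp)$ does not depend on $k$. Let $G_M \in M_n(\cO_{\cK})$ be the class of the sequence $\theta_{k_i}(\varphi^{k_i-1}(P)\cdots\varphi^M(P))$. It follows that
\begin{equation}\label{eq:GM}
G_M \cdot \iota(\varphi^M U) = U_0.
\end{equation}
The determinant of $\theta_k(\varphi^{k-1}(P)\cdots P)$ is a unit times $\big((\varepsilon_1 - 1)/(\varepsilon_{k+1}-1)\big)^c$, which has bounded valuation. So $\det G_0 \ne 0$, and hence $\det U_0 \ne 0$. Thus $\ell = \lambda U_0$ is a non-zero row vector over $\Cp$.

For $k \ge M$ we have $f_k \equiv \lambda\,\varphi^{k-1}(P)\cdots\varphi^M(P)\, Q_{M-1}\cdots Q_0\,\bz \bmod p^{M+1}$. Apply $\theta_{k}$, pass to $\cK$, and use \eqref{eq:GM}. This gives
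\[ 0 \equiv \ell\cdot\iota\left(\varphi^M(U)^{-1}Q_{M-1}\cdots Q_0\,\bz\right) = \ell\cdot\iota(U^{-1}Y_M\bz) \pmod{p^{M+1}\cO_{\cK}}. \]
Letting $M \to \infty$, we obtain $\ell\cdot\iota(y) = 0$.

\emph{Step 3: using irreducibility.} Let $\breve E = \Qpur E \subset \Cp$. By Lemma \ref{lem:disjoint}, the field $B\breve E = B \otimes_{\Qpur}\breve E$ is linearly disjoint from $\Cp$ over $\breve E$. So $\ell'\cdot\iota(y) = 0$ for some non-zero $\ell' \in \breve E^n$.

The ring $\Qpur\otimes_{\Qp}E$ is a product of totally ramified extensions of $\Qpur$, and $A[1/p]$ is a corresponding product of fields. The map $\iota$ identifies one factor of $A[1/p]$ with $B\breve E$, and the matching factor of $\Qpur\otimes E$ with $\breve E$. Since $H_0$ acts trivially on $\Qpur\otimes E$, it preserves this factor of $A[1/p]$ and acts on it $\breve E$-linearly.

Now $H$ fixes $\OE$, so $\sigma(y) = \rho_P(\sigma)^{-1}y$. Hence $\ell'\rho_P(\sigma)^{-1}\cdot\iota(y) = 0$ for all $\sigma \in H_0$. By absolute irreducibility the rows $\ell'\rho_P(\sigma)^{-1}$ span $\breve E^n$, so $\iota(y) = 0$. This is impossible: $\iota(U)$ is invertible, $Y\bz \ne 0$, and $\iota$ is injective on the discrete valuation ring $\OE$ because $\iota(p) \ne 0$.
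\end{proof}

\begin{remark}
The principle that vanishing along the cyclotomic tower produces a subrepresentation is familiar from the theory of universal norms \cite{Ber05}. There one assumes vanishing at every level. Theorem \ref{thm:zero} needs only smallness at infinitely many levels. For two-dimensional representations, valuations of such matrix products are studied by direct computation in \cite{LLZ17}.
\end{remark}

\subsection{Crystalline matrices}

The series $\mu = p/(q - X^{p-1})$ is a unit of $\Zp[[X]]$. Put
\begin{equation}\label{eq:qt}
\tilde q = \mu q = p + \mu X^{p-1}.
\end{equation}
For $a \in \cO$ and an integer $m \ge 0$ with $2m + 2 < p$, we write $w = 2m+1$ and
\[ P_{m,a} = \begin{pmatrix} a & -\tilde q^{\,w} \\ 1 & 0\end{pmatrix}. \]

\begin{proposition}
The representation $\rho_{P_{m,a}}$ extends to a crystalline representation $\rho_{m,a}$ of $G_{\Qp}$ with Hodge--Tate weights $0$ and $w$. The inverse of its crystalline Frobenius has characteristic polynomial $x^2 - ax + p^w$.
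\end{proposition}

\begin{proof}
This is the construction of Wach modules in the Fontaine--Laffaille range \cite[\S V.2]{Ber04}, which we recall. Write $P = P_{m,a}$, and let $\gamma \in \Zp^\times$ act by $X \mapsto (1+X)^\gamma - 1$. We seek $G_\gamma = 1 + X^{p-1}Z$, with $Z \in M_2(\fS)$, such that $G_\gamma = P^{-1}\varphi(G_\gamma)\gamma(P)$.

By \eqref{eq:qt}, the matrix $P^{-1}\gamma(P) = \diag(1, (\gamma\tilde q/\tilde q)^w)$ has the form $1 + X^{p-1}Z_0$ with $Z_0 \in M_2(\fS)$. The equation becomes
\[ Z = Z_0 + q^{p-1}P^{-1}\varphi(Z)\gamma(P). \]
As $w \le p-2$, we have $q^{p-1}P^{-1} \in qM_2(\fS)$, so the right side is a contraction for the $(p,X)$-adic topology. There is thus a unique solution, and it is continuous in $\gamma$. Uniqueness gives the cocycle relation.

So $N = \fS^2$, with Frobenius $P^{-1}\varphi$, is a Wach module. By \cite[\S III.4]{Ber04}, every Wach module comes from a crystalline representation, whose filtered $\varphi$-module is $(N/XN)[1/p]$. Here Frobenius acts on $(N/XN)[1/p]$ by $P(0)^{-1}$, and the weights are read off from the elementary divisors $1$ and $q^w$ of $P$.
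\end{proof}

\begin{proposition}\label{prop:irred}
Let $(m_i, a_i)$, for $1 \le i \le l$, be as above, with $0 < v_p(a_i) < \infty$ and with the pairs $(m_i, a_i^2)$ distinct. For any $n_i \ge 0$, the matrix $P = \bigotimes_i \Sym^{n_i}(P_{m_i,a_i})$ has finite height, and $\rho_P|_{H_0}$ is absolutely irreducible.
\end{proposition}

\begin{proof}
The first claim is clear. For the second we work over $\Qpbar$ and write $\rho_i = \rho_{m_i,a_i}$.

Suppose $\rho_i \cong \rho_j\otimes\psi$ for a character $\psi$. Then $\psi$ is crystalline. Comparing Hodge--Tate weights shows that $m_i = m_j$ and that $\psi$ is unramified. Comparing Frobenius polynomials shows that $\psi$ sends Frobenius to a sign $c$, and $a_i = ca_j$. So $i = j$, and $\psi$ is trivial because $a_i \ne 0$.

Each $\rho_i$ is irreducible, since both roots of its Frobenius polynomial have valuation strictly between $0$ and $2m_i+1$. Its projective image is infinite, since its weights are distinct. It does not normalise a torus, since it has no non-trivial self-twist. So its image is Zariski dense in $\PGL_2$.

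By Goursat's lemma, a proper closed subgroup of $(\PGL_2)^l$ surjecting onto each factor projects onto the graph of an inner automorphism in some pair of factors. We have just excluded this, so $G_{\Qp}$ has dense image in $(\PGL_2)^l$. As $H_0$ contains all commutators in $G_{\Qp}$, the Zariski closure of its image in $(\GL_2)^l$ contains $(\SL_2)^l$. This group acts irreducibly on $\bigotimes\Sym^{n_i}$.
\end{proof}

\section{Hecke eigenfunctions on the tree}\label{sect:tree}

\subsection{Setup}

Fix $m \ge 0$ with $2m+2 < p$, a root of unity $\eta \in \cO$, and $a \in \cO$. Let $V_m$ be the space of polynomials $h(z)$ over $E$ of degree $\le 2m$, and $V_m^\circ$ the lattice of those with coefficients in $\cO$. The group $\PGL_2$ acts on $V_m$ by
\[ (gh)(z) = \det(g)^{-m}(g_{11} - g_{21}z)^{2m}\, h(g^{-1}z). \]
For $g_{b,r} = \smat{p^r}{b}{0}{1}$, the lattice $g_{b,r}V_m^\circ$ has basis $p^{rm}\big((z-b)/p^r\big)^i$ for $0 \le i \le 2m$.

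\begin{definition}
Let $\cC$ be the module of functions $f : \GL_2(\Qp)/\GL_2(\Zp) \to V_m^\vee$ such that $f(pg) = \eta^2 f(g)$ and $f(g)(gV_m^\circ) \subseteq \cO$ for all $g$. Define
\[ (Tf)(g) = p^m\Big( \sum_{b \bmod p} f\big(g\smat{p}{b}{0}{1}\big) + f\big(g\smat{1}{0}{0}{p}\big)\Big), \qquad \cD = \ker(T - \eta a : \cC \to \cC). \]
\end{definition}

The module $\cC$ is a product of finite free $\cO$-modules indexed by the vertices of the Bruhat--Tits tree, and we give it the product topology. The group $\GL_2(\Qp)$ acts by $(g'f)(g) = g'\cdot f(g'^{-1}g)$, and this action commutes with $T$. The next lemma is the dual form of a standard observation; compare \cite{Bre}.

\begin{lemma}\label{lem:surj}
The map $T - \eta a : \cC \to \cC$ has a continuous $\cO$-linear section.
\end{lemma}

\begin{proof}
Consider the map $V_m^\circ \to \bigoplus_{b \bmod p} g_{b,1}V_m^\circ$ sending $h$ to $(p^mh)_b$. In the above bases, its reduction modulo $p$ sends $h$ to $(h(b), 0, \dots, 0)_b$. Since $2m < p$, it is a split injection, so its dual is a split surjection. By symmetry, the value of $Tf$ at any vertex can be prescribed freely by choosing the values of $f$ at any $p$ of its neighbours. We can therefore solve $(T-\eta a)f = f'$ linearly in $f'$, working outwards from a base vertex.
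\end{proof}

\subsection{Theta elements}

Let $\Lambda = \cO[[\Zp^\times]]$ and $u = 1+p$. Setting $X = [u]-1$, we have $\Lambda = \fS[\mu_{p-1}]$. We consider the characters $\xi = \chi z^j$ of $\Zp^\times$ with $\chi$ of finite order and $|j| \le m$. We say that $\xi$ has \emph{level} $r$ if $\chi$ has conductor $p^r$. For $r \ge 1$, the ideal of elements of $\Lambda$ vanishing at all $\xi$ of level $\le r$ is
\[ I_r = \Lambda\cdot\prod_{|j| \le m}\big([u]^{p^{r-1}} - u^{jp^{r-1}}\big). \]

Let $\mathcal P_r$ be the module of functions $h$ on $\Zp^\times$ such that, on each class $b + p^r\Zp$, the function $z^mh$ is an $\cO$-linear combination of the $((z-b)/p^r)^i$ with $i \le 2m$. Since $2m < p$, this module is saturated in the module of continuous $\cO$-valued functions. Over $\Qpbar$ it is spanned by the characters of level $\le r$. Hence $\Hom(\mathcal P_r, \cO) = \Lambda/I_r$.

\begin{definition}
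For $f \in \cC$, put $f_{b,r} = (p^m/\eta)^r f(g_{b,r})$. We define $\Theta_r(f) \in \Lambda/I_r$ to be the functional
\[ h \longmapsto \sum_{b \in (\ZZ/p^r)^\times} f_{b,r}\big(z^mh|_{b+p^r\Zp}\big). \]
\end{definition}

Thus $\Theta_r(f)(\chi z^j) = \sum_b\chi(b)f_{b,r}(z^{m+j})$. The map $\Theta_r$ is continuous, and it intertwines $\diag(t,1)$ with $[t]$ for $t \in \Zp^\times$.

\begin{lemma}\label{lem:R}
For each $r \ge 2$ there is $R_r \in \Zp[[X]]$ such that:
\begin{enumerate}[(i)]
\item $I_r = R_rI_{r-1}$;
\item $R_r(\xi) = p^w$ if $\xi$ has level $< r$, and $R_r(\xi) = 0$ if $\xi$ has level $r$;
\item $v_p(R_r(\xi)) = w\,p^{r-r'}$ if $\xi$ has level $r' > r$;
\item $R_r \equiv \varphi^{r-2}(\tilde q^{\,w}) \bmod p^{r-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y = [u]^{p^{r-2}} = \varphi^{r-2}(1+X)$ and $y = u^{p^{r-2}}$, so that $v_p(y-1) = r-1$. Set
\[ R_r = c(Y)\prod_{|i| \le m}\tilde q\,(y^{-i}Y - 1), \]
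where $c$ is the polynomial of degree $\le 2m$ for which $R_r$ takes the value $p^w$ at $Y = y^j$ for all $|j| \le m$.

By \eqref{eq:qt} we have $c(y^j) \equiv 1 \bmod p^{(p-1)(r-1)-1}$. The differences $y^i - y^j$, for $i \ne j$ in this range, have valuation $r-1$. So Lagrange interpolation gives $c \equiv 1 \bmod p^{(p-1-2m)(r-1)-1}$. As $p - 1 - 2m \ge 2$, we get $c \equiv 1 \bmod p^{r-1}$. This proves (iv), and shows that $R_r$ is a unit times $\prod_i (Y^p - y^{ip})/(Y - y^i)$.

Parts (i) and (ii) follow. In (iii), $\xi(Y)$ is a root of unity of order $p^{r'-r+1}$ times a power of $y$, so each of the $w$ factors has valuation $p^{r-r'}$.
\end{proof}

\begin{proposition}\label{prop:threeterm}
For $f \in \cD$ and $r \ge 2$ we have $\Theta_{r+1}(f) \equiv a\Theta_r(f) - R_r\Theta_{r-1}(f) \bmod I_r$.
\end{proposition}

\begin{proof}
The equation $Tf = \eta af$ at $g_{b,r}$ reads
\[ \sum_{b' \equiv b \bmod p^r} f_{b',r+1} + p^{2m}f_{b,r-1} = af_{b,r}, \]
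where $b'$ runs modulo $p^{r+1}$. Let $\xi = \chi z^j$ have level $\le r$. Evaluate at $z^{m+j}$, multiply by $\chi(b)$, and sum over $b \in (\ZZ/p^r)^\times$. The second term gives $0$ if $\xi$ has level $r$, and $p^w\Theta_{r-1}(f)(\xi)$ otherwise. By Lemma \ref{lem:R}(ii), the two sides agree at every such $\xi$.
\end{proof}

\subsection{Coleman maps}

For $r \ge 2$, put $Q^{(r)} = \smat{a}{-R_r}{1}{0}$. By Lemma \ref{lem:R}(iv),
\begin{equation}\label{eq:approx}
Q^{(i+2)} \equiv \varphi^i(P_{m,a}) \bmod p^{i+1} \qquad (i \ge 0).
\end{equation}
We define an integer $n$, and row vectors $\beta_r \in \fS^n$ for $r \ge 2$, as follows.
\begin{itemize}
\item If $a$ is a unit, then $n = 1$ and $\beta_r = \alpha^r$, where $\alpha$ is the unit root of $x^2 - ax + p^w$.
\item If $a$ is not a unit, then $n = 2$ and $\beta_r = (1\ \ 0)\,Q^{(r-1)}\cdots Q^{(2)}$.
\end{itemize}

\begin{proposition}\label{prop:Col}
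There is a continuous, $\cO$-linear, $\Zp^\times$-equivariant map $\Col : \cD \to \Lambda^n$ such that
\[ \Theta_r(f)(\xi) = \big(\beta_r\Col(f)\big)(\xi) \]
for all $f \in \cD$ and all $\xi$ of level $r \ge 2$.
\end{proposition}

\begin{proof}
Write $\Theta_r = \Theta_r(f)$. Suppose first that $a$ is a unit. By Proposition \ref{prop:threeterm}, and since $R_{r+1} \equiv p^w \bmod I_r$, the elements $\alpha^{-r}(\Theta_r - \alpha^{-1}R_r\Theta_{r-1}) \in \Lambda/I_r$ are compatible. We take $\Col(f)$ to be their limit. The formula holds because $R_r$ vanishes at characters of level $r$.

Now suppose that $a$ is not a unit. We claim that there is a unique sequence of lifts $x_r \in \Lambda$ of the $\Theta_r$ satisfying the exact relations
\[ x_{r+1} = ax_r - R_rx_{r-1} \qquad (r \ge 2). \]
Given any lifts $x_{r+1}$ and $x_r$, Proposition \ref{prop:threeterm} and Lemma \ref{lem:R}(i) show that $ax_r - x_{r+1} = R_rx_{r-1}$ for some lift $x_{r-1}$. Descending in this way, we can satisfy any finite number of the relations. Existence follows by compactness.

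For uniqueness, suppose that $x_r \in I_r$ for all $r$. Write $x_r = R_r\cdots R_2\, i_1 x'_r$, where $i_1$ generates $I_1$. Cancelling non-zero-divisors gives $x'_{r-1} = ax'_r - R_{r+1}x'_{r+1}$. Both $a$ and $R_{r+1}$ lie in the Jacobson radical of $\Lambda$. By iteration each $x'_r$ lies in every power of the radical, and so is zero.

Set $\Col(f) = (x_2, x_1)^{\mathsf T}$, so that $x_r = \beta_r\Col(f)$. Linearity and equivariance follow from uniqueness. The map is continuous because its graph is closed and $\Lambda$ is compact.
\end{proof}

\begin{remark}
For elliptic modular forms, factorisations of this kind go back to Pollack \cite{Pol}, Sprung \cite{Spr} and Lei--Loeffler--Zerbes \cite{LLZ10}. The version above is essentially that of Gajek-Leonard and Lei \cite{GL}. We have stated it for the whole module $\cD$ so that it can be applied to coefficient systems.
\end{remark}

\section{A bounded zeta element}

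\subsection{Setup}\label{sect:global}

We now fix the global data.
\begin{itemize}
\item $F$ is a number field of degree $d$, with $e$ archimedean places and finite adeles $\Af$. A superscript $+$ denotes positivity (of the determinant) at the real places.
\item $\pi$ is a cuspidal automorphic representation of $\GL_2/F$, of conductor $\fn$, whose central character $\omega$ has finite order.
\item $\pi$ has \emph{even weights} $k_\tau = 2m_\tau + 2$, indexed by the embeddings $\tau : F \to \CC$. This means that it is cohomological with respect to $V = \bigotimes_\tau V_{m_\tau}$. We put $m_0 = \min_\tau m_\tau$.
\end{itemize}

\begin{assumption}\label{ass}
The prime $p$ splits completely in $F$, is prime to $\fn$, and satisfies $p > k_\tau$ for all $\tau$.
\end{assumption}

We fix an isomorphism $\CC \cong \Qpbar$. This identifies the embeddings $\tau$ with the places $v \mid p$, and it defines $v_p$ on $\CC$. We enlarge $E$ whenever necessary.

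The character $\kappa : \Af^\times \to \Zp^\times$ given by $\kappa(t) = N_{F/\QQ}(t_p)\,|t|$ is trivial on $F^{\times,+}$. For a Dirichlet character $\chi$ of $p$-power conductor, $\pi\otimes\chi$ denotes the twist by the Hecke character $\chi\circ\kappa$, which takes the value $\chi(N\mathfrak l)^{-1}$ on a uniformiser at $\mathfrak l \nmid p$. We write $L(s, \pi\otimes\chi)$ for the finite part of the $L$-function, with centre $s = \tfrac12$.

\subsection{Period integrals}\label{sect:periods}

Let $\cH$ be the product of one hyperbolic plane for each real place and one hyperbolic $3$-space for each complex place. We identify $\RR_{>0}^e$ with the orbit of the base point under the diagonal torus.

We use the following standard form of the Eichler--Shimura--Harder map and the associated integral formula \cite{Har, Hid}; see also \cite{BW}. To each $W$ in the Whittaker model of $\pi_{\mathrm f}$ is attached a family $\Omega_W(g)$, for $g \in \GL_2(\Af)$, of closed, rapidly decreasing, $V^\vee$-valued $e$-forms on $\cH$, holomorphic at the real places. The map $W \mapsto \Omega_W$ is linear and equivariant for right translation, and it is injective on cohomology. For $\gamma \in \GL_2(F)^+$ and $h \in V$ we have $\gamma^*\big(\Omega_W(\gamma g)(\gamma h)\big) = \Omega_W(g)(h)$.

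For $|j| \le m_0$, put $z^{m+j} = \bigotimes_\tau z^{m_\tau+j} \in V$. Then, for every Hecke character $\psi$ of finite order,
\begin{equation}\label{eq:mellin}
\int_{F^{\times,+}\backslash(\RR_{>0}^e\times\Af^\times)} \psi(t)|t|^j\,\Omega_W\big(\diag(t,1)\big)(z^{m+j})\,d^\times t
= c_j\int_{\Af^\times}W\big(\diag(t,1)\big)\psi(t)|t|^j\,d^\times t.
\end{equation}
Here $t$ denotes the finite variable, the right side is defined by analytic continuation in $j$, and $c_j \ne 0$ is independent of $W$ and $\psi$.

\begin{remark}
If $F$ is totally real, then
\[ \Omega_W(g)(h) = \sum_{x \in F^{\times,+}} W(\diag(x,1)g)\prod_\tau \tau(x)^{m_\tau+1}\exp(2\pi i\,\tau(x)z_\tau)\cdot h(z)\,dz, \]
and \eqref{eq:mellin} is the usual unfolding. Each real place contributes a non-zero multiple of $\Gamma(m_\tau+j+1)$ to $c_j$. By Hida's computation \cite{Hid}, each complex place contributes a non-zero multiple of $\Gamma(m_\tau+j+1)^2$.
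\end{remark}

\subsection{$S$-arithmetic cohomology}

The method of this subsection follows Spie\ss{} \cite{Spi}; see also \cite{BG}. Let $\cG = \GL_2(F)^+/F^\times$, and let $K^p$ be the prime-to-$p$ part of $K_1(\fn)$. Let $M$ be a $\GL_2(F\otimes\Qp)$-module with central character $\omega_p^{-1}$. We write $\cA(M)$ for the module of functions $\GL_2(\Af^p)/K^p \to M$ which transform by $\omega$ under the centre. The formula $(\gamma f)(g) = \gamma\cdot f(\gamma^{-1}g)$ defines an action of $\cG$ on $\cA(M)$, and $\cA$ is an exact functor.

Let $\overline{\cH}$ be the Borel--Serre bordification of $\cH$ \cite{BS}. It is contractible, and its boundary is a disjoint union of contractible components indexed by $\mathbf P^1(F)$. So the complex $S_\bullet$ of smooth singular chains of $\overline\cH$ relative to its boundary has homology only in degree $1$, where it equals $\Delta_0 = \operatorname{Div}^0\mathbf P^1(F)$.

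\begin{definition}
We set $\HH^i(M) = \Ext^i_{\ZZ[\cG]}(S_\bullet, \cA(M)) \cong \Ext^{i-1}_{\ZZ[\cG]}(\Delta_0, \cA(M))$.
\end{definition}

Short exact sequences in $M$ give long exact sequences, and the Hecke operators $T_{\mathfrak l}$ for $\mathfrak l \nmid p\fn$ act naturally in $M$.

For each $v \mid p$, choose $\eta_v$ with $\eta_v^2 = \omega_v(p)$. Let $\cC_v$ and $T_v$ be the module and operator of \S\ref{sect:tree} for $(m_v, \eta_v)$. From now on $\cC$ denotes the completed tensor product $\widehat\bigotimes_v\,\cC_v$. We write $\cC_{\CC}$ for the analogous space of $V_{\CC}^\vee$-valued functions with no integrality condition.

\begin{lemma}\label{lem:finite}\
\begin{enumerate}[(i)]
\item The modules $\HH^i(\cC)$ are finitely generated over $\cO$, and $\HH^i(\cC)\otimes_{\cO}\CC = \HH^i(\cC_{\CC})$. This is the $\omega$-part of the compactly supported cohomology, with coefficients in $V^\vee$, of the locally symmetric space of level $K_1(\fn)$.
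\item There is a polynomial $\mathbf t$ in the $T_{\mathfrak l}$, with coefficients in $p\cO$, which kills $\HH^i(\cC)$ for all $i < e$ and has a non-zero eigenvalue on $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\cG$ has finitely many orbits on $\PGL_2(\Af)/K_1(\fn)$, and the stabilisers $\Gamma$ are arithmetic. So $\cA(\cC)$ is a finite product of modules coinduced from finite free $\cO$-modules with an action of such a $\Gamma$. The module $\cA(\cC_{\CC})$ is coinduced from their complexifications. Each $\Gamma$ has finitely many cusps, and $\Gamma$ and its cusp stabilisers are of type $FP_\infty$ \cite{BS}. Hence $\Delta_0$ is of type $FP_\infty$ over $\ZZ[\Gamma]$, and (i) follows from Shapiro's lemma.

By \cite{Har}, there is no cuspidal cohomology in degrees $< e$, and the remaining Hecke eigensystems are those of sums of two Hecke characters. These differ from the eigensystem of $\pi$ by \cite{JS}. So a suitable polynomial kills the rational cohomology in these degrees but does not kill $\pi$. Multiplying it by a power of $p$ gives (ii).
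\end{proof}

Let $W_0$ be the new vector. Integrating $\Omega_{W_0}$ over chains gives a cocycle in $\Hom_{\cG}(S_e, \cA(\cC_{\CC}))$, and hence a non-zero class $c_\pi \in \HH^e(\cC)\otimes E$ for $E$ large enough. It is an eigenvector for each $T_v$, and we write its eigenvalue as $\eta_va_v$. By Lemma \ref{lem:finite}(i) we have $a_v \in \cO$.

Changing the sign of $\eta_v$ changes the sign of $a_v$ and does not affect $\cC_v$. We choose the signs so that
\begin{equation}\label{eq:signs}
a_v = a_{v'} \quad\text{whenever}\quad (m_v, a_v^2) = (m_{v'}, a_{v'}^2).
\end{equation}
Let $\cD_v$, $\Theta_{v,r}$, $\Col_v$, $n_v$ and $\beta_{v,r}$ be the objects of \S\ref{sect:tree} attached to $(m_v, \eta_v, a_v)$. Put $\cD = \widehat\bigotimes_v\,\cD_v$.

\begin{proposition}\label{prop:lift}
Some $\Phi \in \HH^e(\cD)$ maps to a non-zero multiple of $c_\pi$ in $\HH^e(\cC)\otimes E$.
\end{proposition}

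\begin{proof}
Number the places above $p$ from $1$ to $d$, and put
\[ M_s = \cD_1\mathbin{\hat\otimes}\cdots\mathbin{\hat\otimes}\cD_s\mathbin{\hat\otimes}\cC_{s+1}\mathbin{\hat\otimes}\cdots\mathbin{\hat\otimes}\cC_d. \]
By Lemma \ref{lem:surj} we have exact sequences
\[ 0 \to M_s \to M_{s-1} \xrightarrow{\ T_s - \eta_sa_s\ } M_{s-1} \to 0. \]
Invert $\mathbf t$ in the long exact sequences and use induction on $s$. We find that $\HH^i(M_s)[1/\mathbf t] = 0$ for $i < e$, and that $\HH^e(M_s)[1/\mathbf t]$ is the common kernel of $T_1 - \eta_1a_1, \dots, T_s - \eta_sa_s$ on $\HH^e(\cC)[1/\mathbf t]$. So $c_\pi$ comes from $\HH^e(\cD)[1/\mathbf t]$. Since $\mathbf t$ acts on $c_\pi$ by a non-zero scalar, we can clear denominators.
\end{proof}

\subsection{Interpolation}

Let $\cU$ be a torsion-free subgroup of finite index in $\cO_F^{\times,+}$, embedded in $\cG$ by $x \mapsto \diag(x,1)$. The closure of $\RR_{>0}^e$ in $\overline\cH$ is $[0,\infty]\times\RR^{e-1}$. Its two ends lie in the boundary, and $\cU$ acts on it freely with compact quotient. It therefore has a fundamental class in $H_e(\cU, S_\bullet)$.

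Choose representatives $t_i \in (\Af^p)^\times$ for the narrow class group of $F$. Evaluation at $\diag(t_i,1)$ is a $\cU$-equivariant map $\cA(M) \to M$, since $\diag(\cU,1) \subset K^p$. Combining this with cap product by the fundamental class, we get maps to the coinvariants,
\[ \ev_i : \HH^e(M) \to M_{\cU}, \]
which are natural in $M$. On a class defined by a differential form, $\ev_i$ is integration over a fundamental domain for $\cU$ in $\RR_{>0}^e$.

The tensor product of the $\Col_v$, followed by the norm map $\cO[[(\cO_F\otimes\Zp)^\times]] \to \Lambda$, is a map
\[ \Col : \cD \to \Lambda\otimes_{\cO}\bigotimes_v\cO^{n_v}. \]
Elements of $\cU$ have norm $1$, so this map factors through $\cD_{\cU}$.

\begin{definition}
We set $\bz_\pi = \sum_i[\kappa(t_i)]\cdot\Col(\ev_i\Phi) \in \Lambda\otimes_{\cO}\bigotimes_v\cO^{n_v}$.
\end{definition}

\begin{proposition}\label{prop:interp}
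For each $|j| \le m_0$ there is a constant $C_j \ne 0$ with the following property. If $\chi$ has conductor $p^r$ with $r \ge 2$, and $G(\chi)$ is its Gauss sum, then up to a root of unity we have
\[ \Big(\big(\textstyle\bigotimes_v\beta_{v,r}\big)\,\bz_\pi\Big)(\chi z^j) = C_j\cdot p^{\,r\sum_\tau(m_\tau+j)}\cdot G(\chi)^d\cdot L(\tfrac12+j, \pi\otimes\chi). \]
\end{proposition}

\begin{proof}
Put $\psi = \chi\circ\kappa$. By Proposition \ref{prop:Col}, the left side equals $\sum_i\psi(t_i)|t_i|^j\,\Xi(\ev_i\Phi)$, where
\[ \Xi(f) = \prod_v\big(p^{m_v}/\eta_v\big)^r\sum_{b \in (\cO_F/p^r)^\times}\chi(Nb)\,f(g_{b,r})(z^{m+j}). \]
This formula defines a $\cU$-invariant functional on the whole of $\cC_{\CC}$. By naturality of $\ev_i$ we may thus replace $\Phi$ by $c_\pi$, at the cost of a non-zero constant.

We have $g_{b,r} = \diag(b,1)\,g_{1,r}\,\diag(b^{-1},1)$. So the sum over $i$ and $b$, together with the integral over $\cU\backslash\RR_{>0}^e$, is a fixed multiple of $\#(\cO_F/p^r)^\times$ times the left side of \eqref{eq:mellin} for $W = g_{1,r}W_0$. It remains to compute the local factors of the right side.

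At a finite place $v \nmid p$, the character $\psi_v$ is unramified. The local integral is $L(s, \pi_v\otimes\psi_v)$ at $s = \tfrac12+j$, up to a constant and a root of unity coming from the different.

At $v \mid p$, let $\mathbf e_v$ be the additive character of the Whittaker model, which has conductor $\Zp$. The integral is
\[ \int_{\Qp^\times}\mathbf e_v(t)\,W_{0,v}\big(\diag(p^rt,1)\big)\,\psi_v(t)|t|^j\,d^\times t. \]
Here $\psi_v(p) = 1$ and $\psi_v|_{\Zp^\times} = \chi$, and the Whittaker factor depends only on the valuation of $t$. So only $v_p(t) = -r$ contributes. The result is $\pm W_{0,v}(1)\,p^{rj}G(\chi)/\#(\ZZ/p^r)^\times$. Since $L(s, \pi_v\otimes\psi_v) = 1$, the formula follows.
\end{proof}

\section{Non-vanishing}

\subsection{The main theorem}

Let $\pi$ be as in \S\ref{sect:global}, and let $p$ satisfy Assumption \ref{ass}. Fix a character $\delta$ of $\mu_{p-1}$ and a class $\epsilon \in \ZZ/2$. Let $\cX$ be the set of pairs $(\chi, j)$ such that $|j| \le m_0$, the restriction of $\chi z^j$ to $\mu_{p-1}$ is $\delta$, and $\chi$ has conductor $p^r$ with $r \ge 2$ and $r \equiv \epsilon \bmod 2$.

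\begin{theorem}\label{mainthm}
Exactly one of the following holds.
\begin{enumerate}[(a)]
\item We have $L(\tfrac12+j, \pi\otimes\chi) = 0$ for every $(\chi,j) \in \cX$.
\item For all but finitely many $(\chi,j) \in \cX$, the value $L(\tfrac12+j, \pi\otimes\chi)$ is non-zero, and
\[ v_p\Big(L(\tfrac12+j, \pi\otimes\chi)\Big) = -r\sum_\tau\big(m_\tau+j+\tfrac12\big) + O(1). \]
\end{enumerate}
If $k_\tau \ge 4$ for all $\tau$, then (b) holds.
\end{theorem}

\begin{proof}
Let $S$ be the set of places $v \mid p$ with $0 < v_p(a_v) < \infty$. Let $(\chi,j) \in \cX$ and $\xi = \chi z^j$.

We first remove the places outside $S$. If $a_v$ is a unit, then so is $\beta_{v,r}$. If $a_v = 0$, then $\beta_{v,r}$ is $\pm R_{v,r-1}R_{v,r-3}\cdots$ times a coordinate vector which depends only on $\epsilon$. By Lemma \ref{lem:R}(iii), the value of this scalar at $\xi$ has valuation between $0$ and $1$. We contract the $\delta$-component of $\bz_\pi$ with these coordinate vectors, obtaining an element of $\fS\otimes\bigotimes_{v \in S}\cO^2$.

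Next, let $(m_i, a_i)$ be the distinct pairs among the $(m_v, a_v)$ for $v \in S$, and let $n_i$ be their multiplicities. By \eqref{eq:signs}, the pairs $(m_i, a_i^2)$ are distinct. Places giving the same pair have the same matrices $Q^{(r)}$. So the functional $\bigotimes_{v \in S}\beta_{v,r}$ factors through the quotient $\fS\otimes\bigotimes_i\Sym^{n_i}\cO^2$. Let $\bz$ be the image of our element in this quotient, and put
\[ P = \bigotimes_i\Sym^{n_i}(P_{m_i,a_i}), \qquad Q_k = \bigotimes_i\Sym^{n_i}\big(Q_i^{(k+2)}\big), \qquad \lambda = \bigotimes_i\Sym^{n_i}(1\ \ 0). \]
(If $S$ is empty, these are all equal to $1$.) Up to a non-zero factor of bounded valuation, the left side of Proposition \ref{prop:interp} is then
\begin{equation}\label{eq:value}
\big(\lambda\,Q_{r-3}\cdots Q_0\,\bz\big)\big(u^j\chi(u)-1\big).
\end{equation}
The vector $\bz$ is the same for all $(\chi,j) \in \cX$. If $\bz = 0$, then (a) holds.

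Suppose that $\bz \ne 0$, and fix $j$. By \eqref{eq:approx} we have $Q_k \equiv \varphi^k(P) \bmod p^{k+1}$. The automorphism $1+X \mapsto u^j(1+X)$ of $\fS$ preserves this congruence, since $u^{jp^k} \equiv 1 \bmod p^{k+1}$. By Proposition \ref{prop:irred}, we may apply Theorem \ref{thm:zero} to the images of the $Q_k$ and $\bz$ under this automorphism.

As $\chi(u)$ has order $p^{r-1}$, we conclude that \eqref{eq:value} has valuation bounded above for large $r$. It also has valuation $\ge 0$. Since $v_p(G(\chi)) = r/2$ for $r \ge 2$, Proposition \ref{prop:interp} gives (b). The two cases exclude each other because $\cX$ is infinite.

Finally, if all $k_\tau \ge 4$ then $m_0 \ge 1$, so $\cX$ contains pairs with $j = 1$. The Euler product for $L(s, \pi\otimes\chi)$ converges absolutely for $\Re(s) > 1$ \cite{JS}. Hence $L(\tfrac32, \pi\otimes\chi) \ne 0$, and (a) fails.
\end{proof}

Letting $\delta$ and $\epsilon$ vary, and taking $j = 0$, we obtain the result announced in the introduction.

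\begin{corollary}\label{cor:main}
Let $F$ be any number field, and let $\pi$ be a cuspidal automorphic representation of $\GL_2/F$ with even weights $k_\tau \ge 4$ and central character of finite order. Let $p > \max_\tau k_\tau$ be a prime which splits completely in $F$ and is prime to the conductor of $\pi$. Then
\[ L(\tfrac12, \pi\otimes\chi) \ne 0 \]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{corollary}

\begin{remark}\label{rmk:known}
The closest earlier results are the following.
\begin{itemize}
\item For $F = \QQ$, Corollary \ref{cor:main} is contained in Rohrlich's theorem \cite{Roh84, Roh88}, which also covers weight $2$ and every $p$.

\item If $\pi$ is ordinary at all $v \mid p$, the corollary is a special case of \cite[Theorem A]{DJR} for totally real $F$. For general $F$, see Januszewski \cite{Jan} and Williams \cite{Wil}. These works treat groups of higher rank and do not need $p$ to split. The idea of deducing central non-vanishing from a non-central critical value is taken from them.

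\item Rockwood \cite{Roc} extended that argument to some non-ordinary representations of $\GL_{2n}/\QQ$, under a condition analogous to $a_p = 0$. Each $L$-value is then a multiple of the value of a single measure, so no cancellation can occur. Signed $p$-adic $L$-functions without this condition are constructed in \cite{LR} for $\GL_{2n}/\QQ$, and in \cite{Deo} for Bianchi forms.

\item Kwon--Sun \cite{KS} and Xu \cite{Xu} use analytic methods to treat Hecke characters ramified at a single prime of degree one. For $F \ne \QQ$ these are not cyclotomic twists. Radziwi\l\l{} and Yang \cite{RY} find infinitely many non-vanishing Dirichlet twists for $\GL_4/\QQ$, which applies when $d = 2$, but their conductors are not confined to powers of a given prime.
\end{itemize}
\end{remark}

\begin{remark}
If some weight equals $2$, there is no non-central critical value, and we obtain only the dichotomy in Theorem \ref{mainthm}. In that case one non-zero value in $\cX$ forces almost all the others to be non-zero, but we do not prove that one exists. Our argument also does not cover primes which do not split completely, since Proposition \ref{prop:Col} is specific to $\GL_2(\Qp)$. The bound $p > k_\tau$ is used for the explicit integral formulae of \S\S 2.4--3.
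\end{remark}

\section{Applications}

\subsection{Existence of Dirichlet twists}

Rohrlich \cite{Roh89} showed that every cuspidal representation of $\GL_2/F$ has a non-vanishing central twist by some Hecke character of $F$. In our setting the character can be taken to come from $\QQ$, without knowing that an ordinary prime exists.

\begin{corollary}
For $1 \le i \le l$, let $\pi_i$ be a cuspidal representation of $\GL_2$ over a number field $F_i$, with even weights $\ge 4$ and central character of finite order. Then there are infinitely many Dirichlet characters $\chi$, of either prescribed parity, such that $\prod_iL(\tfrac12, \pi_i\otimes\chi) \ne 0$.
\end{corollary}

\begin{proof}
Infinitely many primes split completely in all the $F_i$. Apply Corollary \ref{cor:main} to a sufficiently large one.
\end{proof}

\subsection{Artin twists of elliptic modular forms}

\begin{corollary}
Let $f$ be an elliptic newform of even weight $k \ge 4$, without complex multiplication. Let $F/\QQ$ be a solvable Galois extension, and $\varrho$ the Artin representation induced from a finite-order character $\psi$ of $G_F$. Let $p > k$ be a prime which splits completely in $F$, and is prime to the level of $f$ and the conductor of $\psi$. Then $L(f\otimes\varrho\otimes\chi, k/2) \ne 0$ for all but finitely many $\chi$ of $p$-power conductor.
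\end{corollary}

\begin{proof}
The base change of $f$ to $F$ exists by \cite{Lan}, and all its weights equal $k$. It is cuspidal because $f$ does not have complex multiplication. Apply Corollary \ref{cor:main} to its twist by $\psi$.
\end{proof}

\end{document}
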